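\documentclass[12pt]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}{Theorem}
\renewcommand*{\thetheorem}{\Alph{theorem}}
\newtheorem*{definition}{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\res}{\operatorname{res}}

\begin{document}

\title[Twists of Lagrangian fibrations with integral fibers]{K\"ahlerness of all Shafarevich--Tate twists of Lagrangian fibrations with integral fibers}
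\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi\colon X\to\PP^n$ be a Lagrangian fibration on a hyperk\"ahler manifold, with reduced and irreducible fibers and $n\ne2$. We prove that $b_3(X)=0$ and that the Shafarevich--Tate group $\Sha$ of $\pi$ has finitely many connected components. Consequently, the twist of $X$ by any element of $\Sha$ is hyperk\"ahler, and the projective twists form a torsor over the torsion subgroup of $\Sha$. Nothing is assumed about the deformation type, the second Betti number or the polarization of the fibers. The proof studies the sections of $\pi$ over the lines in $\PP^n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a \emph{hyperk\"ahler manifold} we mean a simply connected compact K\"ahler manifold $X$ whose holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. Let $\pi\colon X\to B=\PP^n$ be a Lagrangian fibration. Through $\sigma$, a local $1$-form on $B$ gives a vertical vector field, and its flow gives a vertical automorphism. This defines an exact sequence of sheaves
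\begin{equation}\label{exp}
0\to\Gamma\to\Omega^1_B\to Aut^0_{X/B}\to0 .
\end{equation}

\begin{definition}
The group $\Sha=H^1(B,Aut^0_{X/B})$ is the \emph{Shafarevich--Tate group} of $\pi$. For $s\in\Sha$, the \emph{twist} $X^s$ is the manifold obtained by regluing $X$ over an open cover of $B$ along a cocycle representing $s$.
\end{definition}

The image $\Sha^0$ of $H^1(B,\Omega^1_B)=\CC$ is the identity component of $\Sha$, and $\Sha/\Sha^0=H^2(B,\Gamma)$ is finitely generated. All twists are holomorphic symplectic, but they need not be K\"ahler.

Abasheva and Rogov \cite[Theorem B]{AR} proved that, for projective $X$ satisfying a genericity condition, the twists by elements of $\Sha^0$ are hyperk\"ahler, and they determined the projective ones. Soldatenkov and Verbitsky \cite{SV} and Abasheva \cite{Aba} removed the genericity condition. Abasheva's theorem covers every $s$ with a positive multiple in $\Sha^0$. There remain the classes of infinite order in $\Sha/\Sha^0$, about which Abasheva and Rogov ask in \cite[Subsection 5.2]{AR}. When the fibers are \emph{integral}, that is, reduced and irreducible, they show that no such classes exist provided that $b_3(X)=0$. We prove that this last condition is automatic.

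\begin{theorem}\label{A}
Let $\pi\colon X\to\PP^n$ be a Lagrangian fibration with integral fibers on a hyperk\"ahler manifold, and let $n\neq2$. Then $H^3(X,\Q)=0$ and the group $\Sha/\Sha^0$ is finite.
\end{theorem}

Together with \cite{Aba}, this extends the K\"ahlerness theorem to the entire group $\Sha$.

\begin{theorem}\label{B}
Under the assumptions of Theorem \ref{A}, the twist $X^s$ is hyperk\"ahler for every $s\in\Sha$. The elements $s$ for which $X^s$ is projective form a coset of the torsion subgroup of $\Sha$.
\end{theorem}

The hypothesis on the fibers cannot be omitted. Generalized Kummer varieties have $b_3=8$, and the non-K\"ahler Bogomolov--Guan manifolds occur among their twists \cite[Remark 6.3.13]{Aba}. The hypothesis $n\ne2$ is a limitation of the proof, which needs at least a two-parameter family of lines through a point of $B$. We do not settle the case of fourfolds.

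Here is the idea of the proof. The sections of $\pi$ over a variable line give a definite lattice $M$ with finite monodromy. Evaluating them at a point $b$ produces subvarieties of the fiber over $b$, and a class in $H^3(X,\Q)$ would give these subvarieties $1$-forms that do not come from the fiber. Because the fibers are integral, $M$ is controlled by a root system. For the classical root systems the extra $1$-forms contradict the Torelli theorem for curves. For the exceptional ones we either reach a numerical contradiction or find that one of the subvarieties is an ample divisor with mild singularities.

Sections over lines were studied in \cite{BKV,KS}. Root systems and the Radon transform also appear in recent work on hyperk\"ahler manifolds of large dimension \cite{HD,Rep}. The link between Gauss maps and Weyl groups is due to Kr\"amer \cite{Kra}, and the lattice $U$ below is of the kind studied by Kanev \cite{Kan}. We use no results from these papers.

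Section \ref{prelim} collects known facts and describes the monodromy of $\pi$. Section \ref{lines} introduces $M$ and the evaluation maps. In Section \ref{roots} we construct the root system and treat the classical types. Section \ref{exceptional} treats the exceptional types and completes the proofs.

\section{Preliminaries}\label{prelim}

\subsection{Lagrangian fibrations}

Until Subsection \ref{end}, the manifold $X$ is projective, the fibers $X_p=\pi^{-1}(p)$ are integral, and $n\ge3$. Let $\Delta\subset B$ be the discriminant and $B^\circ$ its complement. The local system $V=\Gamma|_{B^\circ}$ has stalk $H_1(F,\Z)$ at a smooth fiber $F$. A polarization $\theta\in H^2(F,\Q)$ is an alternating form on $V$, by which we view the dual lattice $V^*$ inside $V_\Q$. We write $\eta$ for the pullback to $X$ of the hyperplane class, $q$ for the Beauville--Bogomolov--Fujiki form, and $j$ for any inclusion of a dense open subset. We use the following results.

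\begin{enumerate}
\item[(F1)] There are isomorphisms $R^i\pi_*\OO_X\cong\Omega^i_B$ \cite{Mat}. For $i=1$ the subsheaf $R^1\pi_*\Q$ corresponds to $\Gamma_\Q$ \cite[Proposition 4.4]{AR}.
\item[(F2)] The monodromy invariants in $H^*(F,\Q)$ are the polynomials in $\theta$ \cite[Theorem 0.4]{SY}.
\item[(F3)] There is a polynomial $RR$ of degree $n$ with $\chi(X,\mathcal L)=RR(q(\mathcal L))$ for all line bundles $\mathcal L$, and $RR(0)=n+1$. Its coefficients are positive \cite{Jia}. After a shift of the variable it has the parity of $n$; this is read off from the expression for $RR$ through Chebyshev polynomials in \cite{NW}.
\item[(F4)] Some twist of $X$ is a projective hyperk\"ahler manifold whose fibration has a section \cite[Theorem 6.13]{Sac}. The locus where this fibration is smooth is an algebraic group scheme with analytification $\Omega^1_B/\Gamma$, and it acts on the total space \cite{AF,Sac}.
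\item[(F5)] Let $p$ be a general point of a component of $\Delta$. The normalization of $X_p$ is a $\PP^1$-bundle over an abelian variety. The singular locus of $X_p$ is a union of compact orbits of dimension $n-1$. Transversally to them, $X_p$ has a curve singularity of type $A_1$, $A_2$, $A_3$ or $D_4$ \cite{HO}.
\end{enumerate}

\subsection{Reduction to intersection cohomology}

\begin{lemma}\label{R2}
The sheaf $R^2\pi_*\Q$ has no non-zero local sections supported on $\Delta$.
\end{lemma}
\begin{proof}
Let $O$ be a small ball around $p$, and let $z\in H^2(\pi^{-1}(O),\Z)$ vanish on the smooth fibers. Its image in the locally free sheaf $R^2\pi_*\OO_X$ is zero, so $z=c_1(\mathcal L)$ for a line bundle $\mathcal L$. If $\mathcal A$ is ample, then $\mathcal L\cdot\mathcal A^{n-1}$ and $\mathcal L^2\cdot\mathcal A^{n-2}$ vanish on $X_p$ by flatness. As $X_p$ is integral, a power of $\mathcal L|_{X_p}$ is algebraically trivial \cite[Theorem 9.6.3]{Kle}. Hence $z|_{X_p}$ is torsion.
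\end{proof}

Let $IC$ be the intersection complex of $V_\Q$, normalized to begin in degree $0$, and put
\[
A=IH^2(B,V_\Q).
\]

\begin{cor}\label{b3}
We have $\mathcal H^1(IC)=0$ and $b_3(X)=2\dim A$.
\end{cor}
\begin{proof}
By the decomposition theorem \cite{BBD}, $R\pi_*\Q=\bigoplus\mathcal P_i[-i]$ with $\mathcal P_i[n]$ perverse and $\mathcal P_1\cong\mathcal P_{2n-1}$. A summand of $\mathcal P_1$ with support of codimension $c$ contributes to $R^{2n-1+c}\pi_*\Q$, so $c\le1$. By Lemma \ref{R2}, $\mathcal H^1(\mathcal P_1)=0$, which excludes $c=1$. Thus $\mathcal P_1=IC$. Finally, $\dim H^2(B,\mathcal P_1)=h^{1,2}(X)$ by \cite[Theorem 0.2]{SY}, and $h^{0,3}(X)=0$.
\end{proof}

Our goal is to prove that $A=0$. Twisting does not change $V$, so by (F4) \emph{we assume from now on that $\pi$ has a section $\Sigma$}. We take it as the zero section.

\subsection{Monodromy}

The next lemma is a form of the N\'eron property; compare \cite{Kim}. Superscripts denote invariants and subscripts denote coinvariants.

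\begin{lemma}\label{neron}
Let $p\in B$, and let $T$ be the monodromy around $p$ along a general line through $p$. Then $(V\otimes\Q/\Z)^T=\Gamma_p\otimes\Q/\Z$. In particular, $V^T=\Gamma_p$, the group $V_T$ is torsion-free, and $\Gamma=j_*V$.
\end{lemma}
\begin{proof}
The critical points of $\pi$ on $X_p$ form a set of dimension at most $n-1$. Where $d\pi$ has rank $k$, the orbits have dimension $k$, and the image of $d\pi$ is constant along them. These $k$-dimensional images therefore depend on at most $n-1-k$ parameters. So the direction of a general line is not in the image of $d\pi$ at any critical point.

An element of $(V\otimes\Q/\Z)^T$ is a torsion section over a punctured disc in this line. It is a branch of an algebraic curve, so it extends across $p$. The extension avoids the critical points by the choice of the line. It thus has the form $\exp(v)$ with $v$ holomorphic on the disc and $\exp(Nv)=0$ for some $N>0$. The kernel of $\exp$ is \'etale over $B$, so $Nv\in\Gamma_p$. This proves the first claim. The others follow because $\Gamma_p$ is saturated in $V$ and the torsion of $V_T$ is the cokernel of $V^T\otimes\Q/\Z\to(V\otimes\Q/\Z)^T$.
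\end{proof}

\begin{lemma}\label{codim1}
Let $T$ be the monodromy around a component of $\Delta$, and let $I=(T-1)V$. Either $\rk I=1$ and $T$ is a transvection, or $\rk I=2$ and $T$ has order $3$, $4$ or $6$. In both cases $-1$ is not an eigenvalue of $T$. Order $3$ occurs only for the singularity $D_4$.
\end{lemma}
\begin{proof}
Let $p$ be a general point of the component. Two elements of $V^T=\Gamma_p$ define an action of $S^1\times S^1$ near $X_p$. Their product under $\theta$ is the integral of the polarization over any orbit of this action. Take an orbit inside a component $O$ of the singular locus of $X_p$. The map $\Gamma_p\to H_1(O,\Z)$ has finite cokernel, since $O$ is a quotient of the algebraic group $\Omega^1_{B,p}/\Gamma_p$. By (F5), $\theta|_{V^T}$ has rank $2n-2$.

Since $I_\Q=(V^T_\Q)^\perp$, either $\rk I=1$, or $I_\Q$ is a plane complementary to $V_\Q^T$. The eigenvalues of $T$ other than $1$ are among those of the Milnor monodromy of the singularities in (F5). These have order $6$ for $A_2$, order $4$ for $A_3$, and order $3$ for $D_4$.
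\end{proof}

\begin{lemma}\label{noinv}
The coinvariants of $V$ and the invariants of $V\otimes\Q/\Z$ under $\pi_1(B^\circ)$ vanish.
\end{lemma}
\begin{proof}
The section splits $H_1(\pi^{-1}(B^\circ),\Z)$ as $V_{\pi_1(B^\circ)}\oplus H_1(B^\circ,\Z)$. The meridians of the components of $\pi^{-1}(\Delta)$ can be taken in $\Sigma$, and they generate the second summand. Hence $V_{\pi_1(B^\circ)}=H_1(X,\Z)=0$.

By Lemma \ref{neron}, a non-zero invariant of $V\otimes\Q/\Z$ is a nowhere vanishing torsion section $\tau$ of $Aut^0_{X/B}$. It acts trivially on all $R^i\pi_*\Q$, hence unipotently on $H^*(X,\Q)$, and hence trivially on $H^*(X,\Q)$. But $\Sigma\cdot\tau(\Sigma)=0$, whereas $\Sigma^2=c_n(\Omega^1_B)\neq0$.
\end{proof}

\subsection{The general fiber}

For related results on very general fibers, see \cite{Var}.

\begin{prop}\label{simple}
A very general fiber $F$ is a simple abelian variety.
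\end{prop}
\begin{proof}
\textbf{Step 1: if $F$ is not simple, the monodromy is finite.} The monodromy normalizes $E=\operatorname{End}(F)_\Q$ and, by (F2), permutes its simple factors transitively. Decompose $V_\CC$ into blocks $S_k\otimes S'_k$, where the $S_k$ are the simple $E_\CC$-modules. The dimensions of $S_k$ and $S'_k$ do not depend on $k$. If $\dim S'_k=1$, then $F$ has complex multiplication. The period map is then constant, and the monodromy is finite.

Let $\dim S'_k\ge2$, and let $T$ be as in Lemma \ref{codim1}. It has at most two eigenvalues other than $1$, and $-1$ is not among them, so it preserves every block. Such elements generate the monodromy. Therefore $E$ is simple, the blocks are Galois conjugate, and $\dim S_k\ge2$ because $F$ is not simple. On each block, $T$ is a tensor product of two operators. This rules out transvections. For $T$ of finite order, the eigenvalues on a block form a matrix of rank one. At most two entries differ from $1$, and they are distinct. So a block on which $T\ne1$ has size $2\times2$ and contains both of them. This block is Galois stable, which gives $n=2$, a contradiction.

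\smallskip
\textbf{Step 2: finite monodromy forces $n=4$.} A finite monodromy group acts on the Lie algebra of $F$, irreducibly by (F2). It is generated by complex reflections of order greater than $2$, so it is primitive. By \cite{ST} it is $G_{25}$ with $n=3$ or $G_{32}$ with $n=4$. In these groups all reflections have order $3$ and are conjugate up to inversion, and the center contains a primitive cube root of unity $\zeta$.

By Lemma \ref{noinv}, $V$ is spanned by the subgroups $(T-1)V$. So $V$ is the root lattice of the group. This is the Hermitian $\Z[\zeta]$-lattice with tridiagonal Gram matrix having $3$ on the diagonal and $\pm\sqrt{-3}$ next to it. The determinant is $9$ for $n=3$ and for $n=4$. A vector of $V_\Q$ is invariant modulo $V$ exactly when its products with the roots are divisible by $\sqrt{-3}$. As $9/(\sqrt{-3})^3$ is not a unit, the case $n=3$ contradicts Lemma \ref{noinv}.

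\smallskip
\textbf{Step 3: the group $G_{32}$.} Let $\theta$ be the polarization given by the Hermitian form. It has degree (Pfaffian) $9$ on $V$, and also on $V^T$, which is the root lattice of $G_{25}$. The Poincar\'e bundle gives a line bundle $\mathcal L$ on $X$ of class $2\theta$ on the smooth fibers. We write $\theta$ also for $c_1(\mathcal L)/2$.

All singularities in (F5) are of type $D_4$. Along $\Delta=\{t=0\}$ the vanishing periods grow like $d(t^{2/3})$. The determinant of the periods is thus a multivalued $4$-form on $B$, without zeros and with a pole of order $1/3$ along $\Delta$. Hence $\deg\Delta=15$.

The normalization of a general singular fiber is obtained from its smooth locus by adding one copy of the abelian threefold with lattice $V^T$. This copy covers the singular locus three times, so $\theta$ has degree $3$ there. Over a general line, the relative cotangent sheaf of $\pi$ embeds in a bundle pulled back from the line. The cokernel has generic length $4$, the Milnor number, along the singular loci. As in \cite{Saw}, we obtain
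\[
\theta^4\eta^4=9\cdot4!,\qquad c_2(X)\,\theta^3\eta^3=15\cdot4\cdot3\cdot3!.
\]
In the variable $x=q/2q(\theta,\eta)$, the Fujiki relations give $RR=\frac38x^4+\frac52x^3+\cdots$. By (F3),
\[
RR=f(y)=\tfrac38y^4+ay^2+c,\qquad y=x+\tfrac53,\qquad f(\tfrac53)=5.
\]
The bundles $\mathcal L+k\eta$ show that $f$ maps some coset $y_0+\Z_3$ into $\Z_3$. If $y_0\notin\Z_3$, then $y^2$ ranges over $y_0^2+y_0\Z_3$. The second difference of $f$ in the variable $y^2$, with step $y_0$, is then $\frac34y_0^2\notin\Z_3$, which is impossible. If $y_0\in\Z_3$, then $a,c\in\Z_3$, so $f(\frac53)$ has valuation $-3$. This is impossible too.
\end{proof}

\section{Sections over lines}\label{lines}

\subsection{The lattice $M$}

Let $G^\circ$ be the space of lines in $B$ transversal to $\Delta$. The groups
\[
H=H^1(L,\Gamma)=H^1(L,j_*V),\qquad L\in G^\circ,
\]
form a local system. Let $W$ be its monodromy group. By Zariski's theorem $\pi_1(L\cap B^\circ)$ surjects onto $\pi_1(B^\circ)$. So Lemma \ref{noinv} shows that $H$ is torsion-free and that $H^0(L,\Gamma)=H^2(L,\Gamma)=0$. The cup product and $\theta$ define a non-degenerate symmetric form on $H_\Q$. Since the groups $V_T$ are torsion-free, Poincar\'e duality identifies the dual lattice $H^*$ with $H^1(L,j_*V^*)$.

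By the global invariant cycle theorem and Corollary \ref{b3}, the subspace $H_\Q^W$ is the image of $IH^1(B,V_\Q)=H^1(B,\Gamma_\Q)$. Let $M\subset H$ be its orthogonal complement, and put $r=\rk M$.

\begin{lemma}
The lattice $M$ is definite, and $W$ is finite. Every $m\in M$ is the class of a unique section $s_m$ of $\Omega^1_B/\Gamma$ over $L$.
\end{lemma}
\begin{proof}
The space $H_\Q$ is a polarized Hodge structure of weight two \cite{Zuc}. By (F1), its $(0,2)$-part is $H^1(L,\Omega^1_B|_L)$. This line is the image of $H^1(B,\Omega^1_B)$, so it is spanned by the invariant class $\bar\sigma$. Hence $M$ has type $(1,1)$ and is definite. The last claim follows from \eqref{exp}, since $H^0(L,\Omega^1_B|_L)=0$.
\end{proof}

We choose the sign of the form so that $M$ is positive definite. Fix a very general point $b\in B$ and a general plane $\Pi$ through it, and put $F=X_b$. Let $\PP_b\cong\PP^{n-1}$ be the space of lines through $b$, and let $\ell\subset\PP_b$ be the pencil of those lying in $\Pi$. Put $\PP_b^\circ=\PP_b\cap G^\circ$ and $\ell^\circ=\ell\cap G^\circ$.

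\begin{lemma}\label{generate}
The group $\pi_1(\ell^\circ)$ surjects onto $W$.
\end{lemma}
\begin{proof}
It has the same image $W'$ as $\pi_1(\PP_b^\circ)$. The space of pointed lines is a fibration with fiber $\PP_b^\circ$ over a Zariski open set $B'\subset B$. Hence $W'$ is normal and $W/W'$ is a quotient of $\pi_1(B')$. The latter group is generated by loops in one general line, and moving the point along a fixed line does not affect $H$.
\end{proof}

\subsection{Pencils of lines}\label{pencils}

Each line of $\ell\setminus\ell^\circ$ fails to be transversal to $\Delta$ at exactly one point $p_i$. We call the index $i$ \emph{tangent} if the line is simply tangent to $\Delta\cap\Pi$ at $p_i$. Otherwise the line passes in a general direction through a singular point $p_i$, and we call $i$ \emph{singular}.

Choose standard generators $g_i$ of $\pi_1(\ell^\circ)$, with images $w_i\in W$. Let $\DD_i$ be the intersection of a nearby line with a small ball around $p_i$. There are restriction and variation maps
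\[
H\xrightarrow{\ \res\ }H^1(\DD_i,\Gamma)\xrightarrow{\ \var\ }H^1_c(\DD_i,\Gamma)\longrightarrow H,
\]
whose composition is $w_i-1$. Let $\Phi_i\subset H$ be the image of $H^1(\DD_i,\Gamma)$. Classes from $H^1(B,\Gamma_\Q)$ vanish on $\DD_i$, so $H^1_c(\DD_i,\Gamma)$ maps into $M$.

\begin{lemma}\label{local}
\begin{enumerate}
\item Let $i$ be tangent. Then $H^1(\DD_i,\Gamma)\xrightarrow{\var}H^1_c(\DD_i,\Gamma)\to\Phi_i$ are isomorphisms. Either $\rk\Phi_i=1$ and $w_i$ is a reflection, or $\rk\Phi_i=2$ and $w_i$ is a rotation of order $3$, $4$ or $6$ in the plane of $\Phi_i$.
\item Let $i$ be singular. Then $\Lambda_i=H^1_c(\DD_i,\Gamma)$ is an orthogonal direct summand of $M$, and it restricts isomorphically to $H^1(\DD_i,\Gamma)$. Moreover, $(w_i-1)M_\Q=\Lambda_{i,\Q}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The disc $\DD_i$ meets $\Delta$ in two points with the same monodromy $T$. Let $I=(T-1)V$. A class in $H^1(\DD_i,\Gamma)$ is given by the values $(a_1,a_2)\in I^2$ of a cocycle, modulo the diagonal. So it is determined by $a=a_1-a_2$. The group $H^1_c(\DD_i,\Gamma)$ consists of the pairs with $a_1+Ta_2=0$. The half twist sends $(a_1,a_2)$ to $(a_1-Ta,a_1)$. Thus $\var(a)=(-Ta,a)$, and this restricts to $-(1+T)a$. By Lemma \ref{codim1}, $\Phi_i\cong I$, with $w_i$ acting as $-T$. The claim follows.

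(2) Let $T$ be the monodromy along $\partial\DD_i$. By Lemma \ref{neron}, both $H^0(\DD_i,\Gamma)$ and $H^0(\partial\DD_i,V)$ equal $\Gamma_{p_i}$. By duality, the surjection $V_T=H^1(\partial\DD_i,V)\to H^2_c(\DD_i,\Gamma)$ has finite kernel. As $V_T$ is torsion-free, it is bijective. The exact sequence of the pair now shows that $H^1_c(\DD_i,\Gamma)\to H^1(\DD_i,\Gamma)$ is bijective. This map factors through $H$, so $H=\Lambda_i\oplus\ker(\res)$, and $\ker(\res)=\Lambda_i^\perp$. By the local invariant cycle theorem for $IC|_\Pi=\Gamma_\Q|_\Pi$, the $w_i$-invariant classes come from the special line. Hence they lie in $\ker(\res)_\Q$.
\end{proof}

Let $f\colon\widetilde\Pi\to\ell$ be the blow-up of $\Pi$ at $b$. Lemma \ref{local} gives $Rf_*\Gamma_\Q=j_*H_\Q[-1]$. Therefore
\[
U=H^2(\widetilde\Pi,\Gamma)/\text{torsion}
\]
is a lattice in $U_\Q=H^1(\ell,j_*M_\Q)$, with the alternating form induced by the form on $M$. Restriction to the exceptional curve gives $\rho\colon U\to V_b$. The blow-up formula gives an orthogonal decomposition of lattices
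\begin{equation}\label{split}
U=V_b\oplus U',\qquad U'=\ker\rho=H^2(\Pi,\Gamma)/\text{torsion}.
\end{equation}
The form on the first summand is $\pm\theta$. By the weak Lefschetz theorem, $A$ embeds in $U'_\Q$.

\begin{lemma}\label{cocycles}
The lattice $U\subset H^1(\ell^\circ,M_\Q)$ consists of the classes of the cocycles $c$ with $c(g_i)\in\Phi_i$ for all $i$.
\end{lemma}
\begin{proof}
Remove one general line of the pencil from $\widetilde\Pi$, and call the result $\Pi'$. Let $L$ be another such line. By excision, $H^2(\Pi',L;\Gamma)=\bigoplus H^1(\DD_i,\Gamma)$. This group surjects onto $H^2(\Pi',\Gamma)$, and an element $(c_i)$ gives the cocycle $g_i\mapsto\var(c_i)$. Finally, $H^2(\widetilde\Pi,\Gamma)$ is the kernel of the residue map $H^2(\Pi',\Gamma)\to H$ along the removed line. As $H$ is torsion-free, the residue vanishes exactly when the cocycle is defined on $\pi_1(\ell^\circ)$.
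\end{proof}

\subsection{Evaluation at a point}

Let $Z\to\PP_b$ be the normal finite Galois cover with group $W$ that trivializes $M$. The values $s_m(b)$ define rational maps
\[
u_m\colon Z\dashrightarrow F,\qquad m\in M,
\]
which are additive and $W$-equivariant in $m$. For a finite $W$-stable set $\mathcal E\subset M$, let $Z_{\mathcal E}\to\PP_b$ be the normal finite cover with fiber $\mathcal E$. The $u_m$ define a map $u\colon Z_{\mathcal E}\dashrightarrow F$. The preimage of $\ell$ in $Z_{\mathcal E}$ is a smooth curve $C_{\mathcal E}$. The map of local systems $\Q[\mathcal E]\to M_\Q$ induces $\kappa\colon H^1(C_{\mathcal E},\Q)\to U_\Q$.

Consider the extension of local systems on $\PP^\circ_b$
\begin{equation}\label{ext}
0\to V_b\to H^1(L,b;\Gamma)\to H\to0 .
\end{equation}
The class $m$ is that of the torsor of logarithms of $s_m$. So a lift $\tilde m$ of $m$ amounts to a logarithm $\log\tilde m\in T_b^*B=T_0F$ of $s_m(b)$.

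\begin{lemma}\label{irreducible}
\begin{enumerate}
\item Under Poincar\'e duality, $u_*\colon H_1(C_{\mathcal E},\Z)\to V_b$ is equal to $\pm\rho\kappa$.
\item The $W$-module $M_\Q$ is irreducible. For $m\ne0$, the map $u_m$ is non-constant over $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On $H^1_c(\ell^\circ,H)$, the map $\rho$ is, up to sign, the boundary map of \eqref{ext} with values in $H^2_c(\ell^\circ,V_b)=V_b$. On the class dual to a loop in $C_{\mathcal E}$, this boundary map gives the monodromy of $\tilde m$ along the loop. That is the period of $\log u$.

(2) By \eqref{split}, $M\ne0$. Let $M_\Q=M_1\oplus M_2$ be an orthogonal $W$-stable decomposition. As $b$ moves in $\Pi$, the local system $U_\Q$ is the sum of $V_\Q$ and a constant one. The induced projectors on $U_\Q$ are flat and self-adjoint. They preserve $V_\Q$, and by (F2) they act on it as scalars. So we may assume that $\rho$ kills $H^1(\ell,j_*M_1)$. For $m\in M\cap M_1$ and $w\in W$, part (1) and Lemma \ref{generate} give $s_{wm}(b)=s_m(b)$. This holds for general $b\in L$, so $wm=m$, and hence $m=0$. Thus $M_\Q$ is irreducible. It follows that $\kappa$ is onto for every non-zero orbit, which gives the last claim.
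\end{proof}

The tangent space of $\PP_b$ at $L$ is $N=T_bB/T_bL$, up to a scalar. Its dual $N^*$ is a hyperplane in $T_0F$.

\begin{lemma}\label{symmetric}
At a point over $L\in\PP_b^\circ$, the differential $du_m$ maps $N$ to $N^*$. It is given by a symmetric form $\beta_m$ on $N$, which depends linearly on $m$.
\end{lemma}
\begin{proof}
Over a small open subset of $G^\circ$, the sections $s_m$ map the universal line to $X$. The pullback of $\sigma$ is a holomorphic $2$-form on a $\PP^1$-bundle, so it comes from a form $\sigma_m$ on the base. Write $T_LG^\circ=H^0(L,\OO(1))\otimes N$. The lines through a fixed point have tangent space $\lambda\otimes N$, where $\lambda$ vanishes at that point. All these subspaces are isotropic for $\sigma_m$, because the fibers of $\pi$ are Lagrangian. Hence
\[
\sigma_m(\lambda\otimes v,\lambda'\otimes v')=\det(\lambda,\lambda')\,\beta_m(v,v')
\]
with $\beta_m$ symmetric. If $\lambda(b)=0\ne\lambda'(b)$, the left side is a fixed non-zero multiple of the pairing of $du_m(v)\in T_b^*B$ with any lift of $v'$ to $T_bB$.
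\end{proof}

We write $h$ for the pullback of the hyperplane class of $\PP_b$ to any of the covers.

\begin{lemma}\label{finite}
Over each line through $b$, the fibration $\pi$ has at most countably many sections. The maps $u_m$ are morphisms, and together they define a finite morphism $Z\to F^r$.
\end{lemma}
\begin{proof}
Suppose there are uncountably many sections over a line $L$ through $b$. By the Lang--N\'eron theorem, the smooth fibers over $L$ have a non-zero constant part. By Proposition \ref{simple} they are constant. Then $\pi^{-1}(L)$ is birational to $L\times F$, and $\sigma$ vanishes on it. This is impossible, as its dimension is $n+1$.

A limit of sections over lines is a section together with vertical rational curves, and $F$ contains no rational curves. So the graph of $u_m$ has countable, hence finite, fibers over $Z$. By Zariski's main theorem, $u_m$ is a morphism.

The nef classes $D_m=u_m^*\theta$ depend quadratically on $m$, so they are defined for all $m\in M_{\mathbb R}$. Their sum over an orthonormal basis is $W$-invariant and non-zero. It is therefore a positive multiple of the ample class $h$, which proves finiteness.
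\end{proof}

\begin{prop}\label{irregularity}
Let $\mathcal E\subset M$ be a non-zero orbit. A smooth projective model of $Z_{\mathcal E}$ has $b_1\ge2n+\dim A$.
\end{prop}
\begin{proof}
The group $IH^2$ of the blow-up of $B$ at $b$, with coefficients in $V_\Q$, is $V_{b,\Q}\oplus A$. The Leray spectral sequence maps it to $H^1(\PP_b^\circ,H_\Q)$. Pairing with the tautological flat section of $M$ maps it further to $H^1(Z_{\mathcal E}^\circ,\Q)$, where $Z_{\mathcal E}^\circ$ is the part over $\PP_b^\circ$. After restriction to the curve over $\ell^\circ$, the composite is the injection
\[
V_{b,\Q}\oplus A\subset U_\Q\hookrightarrow H^1(C_{\mathcal E},\Q),
\]
where the second map is adjoint to $\kappa$. Restriction to this curve is an injective morphism of mixed Hodge structures on $H^1$. So our classes have weight one, and they come from a smooth compactification.
\end{proof}

\section{The root system}\label{roots}

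\subsection{Jacobians and Prym varieties}

The second case of the next statement is modeled on Mumford's analysis of decomposable Prym varieties \cite{Mum}.

\begin{prop}\label{classical}
We have $A=0$ in each of the following cases.
\begin{enumerate}
\item $M_\Q$ is the sum-zero hyperplane in $\Q^{r+1}$, with a multiple of the standard form, $W$ permutes the coordinates, and $\Phi_i=(w_i-1)\Z^{r+1}$ for all $i$.
\item $M_\Q$ has an orthogonal basis $e_1,\dots,e_r$ that $W$ permutes up to sign, and $(w_i-1)e_k\in\Phi_i\subset\bigoplus_l\Z e_l$ for all $i$ and $k$.
\end{enumerate}
\end{prop}
\begin{proof}
It suffices to prove that $U'=0$. Let $C\to\ell$ be the cover given by the action of $W$ on the $r+1$ coordinates, or on the $2r$ vectors $\pm e_k$. It is connected, because $M_\Q$ is irreducible and has no invariants. After clearing denominators, it is one of the curves $C_{\mathcal E}$. We view $U_\Q$ as a Hodge substructure of $H^1(C,\Q)$. By Lemma \ref{irreducible}(1), the decomposition \eqref{split} is one of Hodge structures.

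(1) By Lemma \ref{cocycles}, $U=H^1(C,\Z)$. A Jacobian is indecomposable as a principally polarized abelian variety, so $U'=0$.

(2) Let $\iota$ be the involution of $C$ induced by $-1$. Then $U_\Q$ is the anti-invariant part of $H^1(C,\Q)$, and Lemma \ref{cocycles} gives
\[
(1-\iota)H^1(C,\Z)\subset2U\subset H^1(C,\Z).
\]
Suppose that $U'\ne0$, and let $p'$ be the orthogonal projector onto $U'_\Q$. It preserves $U$. So the Hodge isometry $1-2p'=1-p'(1-\iota)$ preserves $H^1(C,\Z)$. By the Torelli theorem, it or its negative comes from an automorphism of $C$. In the second case, compose this automorphism with $\iota$. Either way, we get an automorphism $\tau\neq1$ that acts trivially on $V_b$. Thus $u\circ\tau-u$ is constant.

At a general point of $C$ over $L$, the tangent vector of $u(C)$ is $\beta_m(v,\cdot)$, where $v$ spans $T_b\Pi/T_bL$. As $\Pi$ is general, $\beta_m(v,v)\neq0$. So this covector cuts out $T_bL$ in $T_b\Pi$. It follows that $\tau$ preserves the map to $\ell$. Then $u_{m'-m}$ is constant over $\ell$ for some $m'\ne m$, contrary to Lemma \ref{irreducible}(2).
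\end{proof}

\subsection{Singular points of the discriminant}

\begin{prop}\label{singular}
If $\Lambda_i\ne0$ for some singular index $i$, then $A=0$.
\end{prop}
\begin{proof}
A definite lattice is uniquely an orthogonal sum of indecomposable sublattices \cite{Kne}. Write $M=M_1\oplus\dots\oplus M_t$ in this way. The group $W$ permutes the summands transitively, and each $\Lambda_i$ is a sum of some of them. If the summands have rank one, Proposition \ref{classical}(2) applies to their generators. We show that they cannot have larger rank.

Suppose they do. Then $w_i$ preserves every summand when $i$ is tangent. Indeed, otherwise the inequality $\rk(w_i-1)\le2$ would make $w_i$ an involution exchanging two summands of rank two, contrary to Lemma \ref{local}(1).

Restrict $Z$ to a general plane in $\PP_b$, and let $S$ be its quotient by the stabilizer of $M_1$. This is a normal surface, finite of degree $t$ over $\PP^2$. The sum of the classes $D_m$ over an orthonormal basis of $M_{1,\mathbb R}$ descends to a nef class $D$ on $S$, with $D\cdot h>0$.

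On a curve in $Z$ fixed pointwise by $w\in W$, we have $u_{wm-m}=0$ for all $m$. So $D$ is trivial on the image of this curve whenever $M_1\subset(w-1)M_\Q$. If $t=1$, such a curve exists because $\Lambda_i=M$. But then $D$ is ample, a contradiction.

Let $t\ge2$. A ramification curve of $S\to\PP^2$ corresponds to a conjugate $w$ of some $w_k$ that moves $M_1$. The index $k$ is singular, so $M_1\subset(w-1)M_\Q$ by Lemma \ref{local}(2). The ramification divisor has class $K_S+3h$, and hence $D\cdot(K_S+3h)=0$. On the other hand, $K_S+2h$ is effective. Indeed, on a general curve $C\in|h|$ we have $h^0(K_C+h)=g(C)-1+t>0$, and these sections extend to a resolution of $S$ by the Kawamata--Viehweg theorem. So $D\cdot(K_S+3h)\ge D\cdot h>0$, a contradiction.
\end{proof}

\subsection{Construction of the roots}

\emph{From now on we assume that $\Lambda_i=0$ for all singular $i$.} These indices have $w_i=1$ and $\Phi_i=0$, and we discard them.

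By Lemma \ref{local}(1), each $\Phi_i$ is similar to $\Z$, to the Eisenstein integers or to the Gaussian integers. So it is the root lattice of a root system $R_i$ with Coxeter element $w_i$. The type of $R_i$ is $A_1$, $A_2$, $B_2$ or $G_2$, according as $w_i$ has order $2$, $3$, $4$ or $6$. In each case $w_i-1$ maps the weight lattice of $R_i$ onto $\Phi_i$. Therefore
\[
P=\{y\in M_\Q\mid(w_i-1)y\in\Phi_i\text{ for all }i\}
\]
consists of the vectors on which the coroots of all $R_i$ are integral. It contains the orthogonal projection of $H$, and in particular it contains $M$.

The reflections in the roots of the $R_i$ thus preserve $M$ and $P$. They generate a finite group $W_R\supset W$. The set $R=W_R\cdot\bigcup R_i\subset M$ is a crystallographic root system, possibly non-reduced, with weight lattice $P$. It spans $M_\Q$ and is irreducible, by Lemma \ref{irreducible}(2).

\begin{cor}\label{ABCD}
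If $R$ has type $A_r$, $B_r$, $C_r$, $D_r$ or $BC_r$, then $A=0$.
\end{cor}
\begin{proof}
In type $A_r$, each $w_i$ is a transposition or a $3$-cycle, and Proposition \ref{classical}(1) applies. In the other types, the standard basis satisfies $R\subset\bigoplus\Z e_k\subset P$, and Proposition \ref{classical}(2) applies.
\end{proof}

\section{Exceptional root systems}\label{exceptional}

Let $R$ be exceptional. Put $p=1$ for $E_6,E_7,E_8$, put $p=2$ for $F_4$, and put $p=3$ for $G_2$. Rescale $\theta$ so that the short roots have square $2$.

\begin{lemma}\label{type}
We have $V\subset V^*\subset p^{-1}V$. The projection $H\to P$ is surjective.
\end{lemma}
\begin{proof}
The nearby cycles of $Rf_*\Gamma$ form the lattice $H$. Its vanishing cycles are the groups $H^1(\DD_i,\Gamma)$, which are the weight lattices of the $R_i$. Verdier duality replaces these lattices by their duals and exchanges restriction with variation. So the proof of Lemma \ref{cocycles} describes $U^*$ as well, with $\Phi_i$ replaced by the coroot lattice $\Phi_i^\vee$. Since $\Phi_i\subset\Phi_i^\vee\subset p^{-1}\Phi_i$, we get $U\subset U^*\subset p^{-1}U$. The first claim follows from \eqref{split}.

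For $E_8$, $F_4$ and $G_2$, the roots span $P$, so $P=M$. For $E_6$ and $E_7$, the lattice $V$ is unimodular, and hence so is $H$. The projection of $H$ is then $M^*$. The root lattices $E_6$ and $E_7$ have no proper integral overlattices, so $M^*=P$.
\end{proof}

\subsection{Principal polarizations}

\begin{prop}\label{principal}
If a multiple of $\theta$ is unimodular on $V$, then $A=0$.
\end{prop}
\begin{proof}
\textbf{Step 1: a twist containing a theta divisor.} The symmetric theta divisors on the smooth fibers form a torsor under $V/2V$. It gives a class $x\in H^1(B^\circ,V\otimes\Q/\Z)$.

Every symplectic automorphism $T$ of $V/2V$ fixes some quadratic refinement of the form. Indeed, for any refinement $\varphi$, the linear form $\varphi\circ T-\varphi$ kills the invariants, so it lies in the image of $T^*-1$. Thus $x$ is trivial near the smooth points of $\Delta$. Its restriction to $L$ therefore lies in $H^1(L,\Gamma\otimes\Q/\Z)=H_\Q/H$, and any representative $y$ satisfies $(w_i-1)y\in\Phi_i$. By Lemma \ref{type}, we may take $y\in H_\Q^W$.

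Restriction from $B^\circ$ to $L\cap B^\circ$ is injective on $H^1$. So $x$ comes from $H^1(B,\Gamma_\Q)$, and it defines a torsion element $s\in\Sha^0$. The twist $X^s$ is a projective hyperk\"ahler manifold \cite[Theorem A]{Aba}. With the appropriate sign of $s$, the theta divisors glue to a divisor on $X^s$ over $B^\circ$. In each chart it consists of branches of an algebraic divisor, namely the union of the $N$-torsion translates of the symmetric theta divisors for some $N$. Its closure is therefore a divisor $\Theta\subset X^s$. It is prime, since $F$ is simple.

\smallskip
\textbf{Step 2: $\Theta$ is covered by sections over lines.} By Lemma \ref{R2}, $\Theta$ is relatively ample, so $\OO(\Theta)$ has no higher direct images. Its direct image is $\OO_B$, because $\Theta$ has no vertical components. Hence
\[
RR\bigl(q(\Theta)+2k\,q(\Theta,\eta)\bigr)=\binom{k+n}{n}.
\]
Let $k_0$ be the value of $k$ at which the argument vanishes. By (F3), the right side has no zeros for $k\ge k_0$, and it equals $n+1$ at $k_0$. So $k_0=1$, that is, $q(\Theta)=-2q(\Theta,\eta)<0$.

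A prime divisor $\Theta$ with $q(\Theta)<0$ is generically fibered by curves of class $-2q(\Theta,\cdot)/q(\Theta)$. Each is a smooth rational curve or a pair of homologous such curves \cite[Proposition 3.1, Corollary 3.6]{Mar}. In our case the class has degree one on $\eta$. So the curves are sections over lines.

\smallskip
\textbf{Step 3: the irregularity.} Let $\Theta_b$ be the fiber of $\Theta$ over $b$. A general point $z\in\Theta_b$ lies on one curve of the family, over a line $L(z)\in\PP_b$. Multiplication by a suitable integer maps $X^s$ to $X$ over $B^\circ$, and it takes this curve to a section of $\pi$. By Lemma \ref{finite}, the map $z\mapsto L(z)$ is generically finite, hence dominant.

After a further multiplication, the class of the section is $m_0+m$, with $m\in M$ and $m_0$ coming from $H^1(B,\Gamma)$. The class $m_0$ vanishes in $H^1(B,\Omega^1_B)$, so it belongs to a section over $B$. Since $\Theta_b$ is infinite, $m\ne0$. We obtain a dominant rational map $\Theta_b\dashrightarrow Z_{Wm}$.

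An irreducible theta divisor is normal and has rational singularities \cite[Theorem 1]{EL}. As $h^1(\OO_{\Theta_b})=n$, a resolution of $\Theta_b$ has $b_1=2n$. Proposition \ref{irregularity} gives $A=0$.
\end{proof}

\subsection{The types $G_2$ and $F_4$}

\begin{prop}\label{GF}
If no multiple of $\theta$ is unimodular on $V$, then $A=0$.
\end{prop}
\begin{proof}
By Lemma \ref{type}, $R$ has type $G_2$ or $F_4$, and $\theta$ has type $(1^{a},p^{\,n-a})$ with $0<a<n$.

\smallskip
\textbf{Step 1: the two root covers.} Let $Y=Z_{\mathcal E}$, where $\mathcal E$ is the set of short roots. A short root outside $R_i$ has products $0,\pm1$ with all coroots of $R_i$. If $\rk R_i=2$, it is therefore fixed by a reflection of $R_i$. Also, $w_i$ is transitive on the root lines of each length in $R_i$. Hence $\pm W$ and $W_R$ have the same orbits on $\mathcal E$. So $Y$ is either irreducible or a union of two components exchanged by $-1$. In both cases the Hodge index inequalities hold on $Y$ for classes invariant under $-1$.

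At the ramification point over the $i$-th line that corresponds to a root $\alpha\in R_i\cap\mathcal E$, the map $u\colon Y\to F$ vanishes. To see this, lift $\alpha$ to $\tilde\alpha$ in \eqref{ext} through $H^1_c(\DD_i,\Gamma)$. The conjugates of $\tilde\alpha$ under $w_i$ add up to zero, and their logarithms have a common limit at that point. In particular, $u$ contracts a divisor.

The same construction applies to $V^*$ with the polarization $p\theta$, which has type $(1^{\,n-a},p^{a})$. Here the vanishing lattices are $H^1_c(\DD_i,j_*V^*)=\Phi_i^\vee$. The short roots are the coroots of the long roots of $R$, and $u$ is given by $\log\tilde m$ modulo $V_b^*$. We call this the \emph{dual side}. All statements below hold on both sides.

\smallskip
\textbf{Step 2: numerical invariants.} Let $D=u^*\theta$, and let $\gamma\in\Lambda^2V_\Q$ be the inverse of $\theta$. By (F2) there are numbers $c_k\ge0$ with
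\[
u_*(h^{n-1-k})=c_k\frac{\gamma^k}{k!}\in H_{2k}(F,\Z),\qquad D^kh^{n-1-k}=c_k\frac{n!}{(n-k)!}.
\]
Integrality shows that $p^{\min(k,n-a)}$ divides $c_k$. We have $c_0=|\mathcal E|$. Since $\sum_{\alpha\in\mathcal E}\alpha\otimes\alpha$ is the scalar $2|\mathcal E|/r$, Lemma \ref{irreducible}(1) gives $c_1=2|\mathcal E|/r$. Thus $(c_0,c_1)$ is $(6,6)$ for $G_2$ and $(24,12)$ for $F_4$.

Up to a fixed factor, $c_2$ is the sum over $\mathcal E$ of the non-negative quartic form $m\mapsto D_m^2h^{n-3}$. The vertices of a regular hexagon, and those of a regular $24$-cell, form spherical $5$-designs. So this sum depends only on the spherical average of the quartic, and $c_2$ is the same on both sides. As $\max(a,n-a)\ge2$, it follows that $p^2$ divides $c_2$.

If $c_2=0$, all the forms $\beta_m$ have rank at most one. They are then proportional, contrary to Lemma \ref{finite}. Next, $D$ is not proportional to $h$ on a general surface section, because $u$ contracts a divisor. So the Hodge index inequality is strict:
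\[
0<c_2<\frac{c_1^2}{c_0}\cdot\frac n{n-1}=\frac{6n}{n-1}\le9 .
\]
This excludes $G_2$. For $F_4$ it leaves $c_2=4$, or else $n=3$ and $c_2=8$.

Suppose that $\Xi=u(Y)$ is a divisor. By Lemma \ref{symmetric}, its tangent hyperplane at the image of a general point over $L$ is $N^*$, and this determines $L$. By Lemma \ref{irreducible}(2), $u$ is then birational onto $\Xi$, and $Y\to\PP_b$ is the Gauss map. Consequently
\begin{equation}\label{gauss}
h=u^*\Xi-J,
\end{equation}
where $J$ is the effective Cartier divisor cut out by the Jacobian ideal of $\Xi$. The class of $\Xi$ is $(c_{n-1}/d)\,\theta$, where $d$ is the degree of $\theta$.

\smallskip
\textbf{Step 3: the case $n=3$.} Here $d=4$ on one side and $d=2$ on the other. We have $h^2=24$, $Dh=36$ and $D^2=6c_2$. If $c_2=4$, then on the side with $d=4$ formula \eqref{gauss} gives $J\cdot D=24-36<0$. This is impossible.

Let $c_2=8$. On a resolution of $Y$, let $E$ be the divisor cut out by the maximal ideal of $0\in F$. Then $\mu=-E^2$ is the multiplicity of $\Xi$ at $0$. Moreover $D\cdot E=0$ and $J\ge(\mu-1)E$. Put $e=E\cdot h$. The class $h-\frac34D$ is orthogonal to $D$ and has square $-3$, so $e^2\le3\mu$. Therefore
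\[
\Bigl(\frac{e^2}3-1\Bigr)e\le J\cdot h=\frac{288}d-24 .
\]
This gives $e\le5$ for $d=4$, and $e\le7$ for $d=2$.

On the other hand, $e$ is at least the number of points of $C_{\mathcal E}$ that map to $0$. The Coxeter element $w_i$ has $\rk R_i$ orbits on $R_i$. By Step 1, each orbit gives such a point on one of the two sides. So the two values of $e$ add up to at least
\[
\sum_i\rk(w_i-1)=2r+\dim U_\Q\ge8+6=14 .
\]
This contradiction excludes $n=3$.

\smallskip
\textbf{Step 4: the case $n\ge4$ with $c_3\ne0$ on some side.} The Hodge index inequality gives
\[
c_3\le\frac{c_2^2}{c_1}\cdot\frac{n-1}{n-2}=\frac{4(n-1)}{3(n-2)} .
\]
Together with the divisibility of $c_3$, this forces $n=4$, $c_3=2$ and $d=2$. So $\Xi$ is an ample divisor of class $\theta$. By \eqref{gauss},
\[
J\cdot D\cdot h=D^2h-Dh^2=48-48=0 .
\]
As $h$ is ample, $u$ maps $J$ to a finite set. Thus $\Xi$ has isolated singularities. Their links are simply connected, since $\Xi$ is a hypersurface of dimension three. By the Lefschetz theorem, a resolution of $\Xi$ has $b_1=2n$. Proposition \ref{irregularity} gives $A=0$.

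\smallskip
\textbf{Step 5: the case $n\ge4$ with $c_3=0$ on both sides.} Now $\rk\beta_\alpha\le2$ for every root $\alpha$. A cubic form that vanishes on all roots of $F_4$ is zero. Indeed, each coordinate plane contains four root lines, so the form involves only square-free monomials. The roots $\frac12(\pm1,\pm1,\pm1,\pm1)$ then kill its coefficients. Applying this to the $3\times3$ minors, we get $\rk\beta_m\le2$ for all $m$.

By Bertini's theorem, a linear system of quadrics of rank at most two either involves only two variables or has a fixed linear factor. The first option contradicts Lemma \ref{finite}, since $n-1\ge3$. So $\beta_m=\xi\cdot\xi_m$ for some covectors $\xi$ and $\xi_m$. The line spanned by $\xi$ is unique, and hence it is defined rationally on $\PP_b$.

Let $\mathcal R\subset Z$ be a ramification divisor with inertia generated by $w_i$, of order $k$, and let $\alpha\in R_i$. At a general point of $\mathcal R$, choose an equation $z$ for it such that $t=z^k$ is an equation of the branch divisor. The map $u_\alpha$ vanishes on $\mathcal R$. So the leading term of $du_\alpha$, in a frame of $T\PP_b$, has the form $dt\otimes v$. By symmetry it is a multiple of $dt^2$. Hence $\xi$ is proportional to $dt$ along the branch divisor.

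Normalize $\xi$ to be regular and non-zero there. On a coordinate vector field tangent to the branch divisor, $\xi$ vanishes to order at least $k$ in $z$. The form $\beta_m$, and hence $\xi_m$, has a pole of order less than $k$. It follows that $du_m(T\mathcal R)\subset\CC\xi$ for all $m$.

So $u_m(\mathcal R)$ is a point, or a curve with tangent direction $\xi$. A curve in the simple abelian variety $F$ has non-constant Gauss map. Therefore the maps $u_m$ together send $\mathcal R$ to a variety of dimension at most one. Since $\dim\mathcal R=n-2\ge2$, this contradicts Lemma \ref{finite}.
\end{proof}

\subsection{Proofs of the main theorems}\label{end}

\begin{proof}[Proof of Theorem \ref{A}]
If $n=1$, then $X$ is a K3 surface and $b_3(X)=0$. Let $n\ge3$. Twists by elements of $\Sha^0$ are deformations of $X$, and some of them are projective \cite[Theorem A, Subsection 5.3]{AR}. So we may assume that $X$ is projective. Proposition \ref{singular}, Corollary \ref{ABCD} and Propositions \ref{principal} and \ref{GF} cover all cases, and they give $A=0$. By Corollary \ref{b3}, $b_3(X)=0$.

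For a fibration with integral fibers, $(\Sha/\Sha^0)\otimes\Q$ embeds in $H^3(X,\Q)$ \cite[Subsection 6.3]{AR}. So the finitely generated group $\Sha/\Sha^0$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{A}, every $s\in\Sha$ has a positive multiple in $\Sha^0$. For such classes, \cite[Theorem A]{Aba} states that $X^s$ is K\"ahler. It also states that, when $X$ is projective, $X^s$ is projective exactly when $s$ is torsion.

The higher direct images of $\OO_{X^s}$ are the sheaves $\Omega^i_B$ \cite[Subsection 2.1]{Aba}. So for $0\le k\le2n$, the number $h^{0,k}(X^s)$ is $1$ for even $k$ and $0$ for odd $k$. A compact K\"ahler holomorphic symplectic manifold with these Hodge numbers is hyperk\"ahler \cite[Proposition A.1]{HN}. Finally, choose $s_0$ with $X^{s_0}$ projective. The projectivity criterion, applied to $X^{s_0}$, shows that $X^s$ is projective exactly when $s-s_0$ is torsion.
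\end{proof}

\begin{thebibliography}{BBD}
\bibitem[Aba]{Aba} A. Abasheva, \emph{Shafarevich--Tate groups of holomorphic Lagrangian fibrations II}, arXiv:2407.09178.
\bibitem[AR]{AR} A. Abasheva, V. Rogov, \emph{Shafarevich--Tate groups of holomorphic Lagrangian fibrations}, Math. Z. 311 (2025), Paper No. 4; arXiv:2112.10921.
\bibitem[AF]{AF} D. Arinkin, R. Fedorov, \emph{Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration}, Duke Math. J. 165 (2016).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BKV]{BKV} F. Bogomolov, L. Kamenova, M. Verbitsky, \emph{Sections of Lagrangian fibrations on holomorphic symplectic manifolds}, arXiv:2407.07877.
\bibitem[EL]{EL} L. Ein, R. Lazarsfeld, \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. 10 (1997).
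\bibitem[HD]{HD} \emph{The second Betti number of hyperk\"ahler manifolds in high dimensions}, arXiv:2612.20935.
\bibitem[HN]{HN} D. Huybrechts, M. Nieper-Wi\ss kirchen, \emph{Remarks on derived equivalences of Ricci-flat manifolds}, Math. Z. 267 (2011).
\bibitem[HO]{HO} J.-M. Hwang, K. Oguiso, \emph{Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration}, Amer. J. Math. 131 (2009).
\bibitem[Jia]{Jia} C. Jiang, \emph{Positivity of Riemann--Roch polynomials and Todd classes of hyperk\"ahler manifolds}, J. Algebraic Geom. 32 (2023).
\bibitem[Kan]{Kan} V. Kanev, \emph{Spectral curves and Prym--Tjurin varieties I}, in: Abelian varieties (Egloffstein, 1993), de Gruyter, 1995.
\bibitem[Kim]{Kim} Y.-J. Kim, \emph{The N\'eron model of a higher-dimensional Lagrangian fibration}, arXiv:2410.21193.
\bibitem[Kle]{Kle} S. Kleiman, \emph{The Picard scheme}, in: Fundamental algebraic geometry, Amer. Math. Soc., 2005.
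\bibitem[Kne]{Kne} M. Kneser, \emph{Zur Theorie der Kristallgitter}, Math. Ann. 127 (1954).
\bibitem[KS]{KS} J. Koll\'ar, G. Sacc\`a, \emph{Sections of Jacobian fibrations over lines}, arXiv:2508.09819.
\bibitem[Kr]{Kra} T. Kr\"amer, \emph{Characteristic cycles and the microlocal geometry of the Gauss map, I}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem[Mar]{Mar} E. Markman, \emph{Prime exceptional divisors on holomorphic symplectic varieties and monodromy reflections}, Kyoto J. Math. 53 (2013).
\bibitem[Mat]{Mat} D. Matsushita, \emph{Higher direct images of dualizing sheaves of Lagrangian fibrations}, Amer. J. Math. 127 (2005).
\bibitem[Mum]{Mum} D. Mumford, \emph{Prym varieties I}, in: Contributions to analysis, Academic Press, 1974.
\bibitem[NW]{NW} M. Nieper-Wi\ss kirchen, \emph{Hirzebruch--Riemann--Roch formulae on irreducible symplectic K\"ahler manifolds}, J. Algebraic Geom. 12 (2003).
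\bibitem[Rep]{Rep} \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.
\bibitem[Sac]{Sac} G. Sacc\`a, \emph{Compactifying Lagrangian fibrations}, arXiv:2411.06505.
\bibitem[Saw]{Saw} J. Sawon, \emph{On the discriminant locus of a Lagrangian fibration}, Math. Ann. 341 (2008).
\bibitem[SY]{SY} J. Shen, Q. Yin, \emph{Topology of Lagrangian fibrations and Hodge theory of hyper-K\"ahler manifolds}, with an appendix by C. Voisin, Duke Math. J. 171 (2022).
\bibitem[ST]{ST} G. C. Shephard, J. A. Todd, \emph{Finite unitary reflection groups}, Canad. J. Math. 6 (1954).
\bibitem[SV]{SV} A. Soldatenkov, M. Verbitsky, \emph{Hermitian-symplectic and K\"ahler structures on degenerate twistor deformations}, arXiv:2407.07867.
\bibitem[Var]{Var} E. Varvak, \emph{The Mumford--Tate group of a very general Lagrangian fiber}, arXiv:2610.02481.
\bibitem[Zuc]{Zuc} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).
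\end{thebibliography}

\end{document}
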